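\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{problem}{\sc Rigidity problem}
\numberwithin{equation}{section}

\title[Rigidity in the singular fractional Yamabe problem]{Rigidity in the singular fractional Yamabe problem on CR, quaternionic and octonionic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
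We classify the positive solutions of the fractional Yamabe equation on the Heisenberg group and its quaternionic and octonionic analogues, with no assumption at infinity. For singular solutions we prove a universal upper bound and a symmetry theorem. Moving planes are replaced by a maximum principle for a plurisubharmonic extension of the solution.
\end{abstract}

\maketitle

\section{Introduction}

Two kinds of results shape the theory of the Yamabe equation on the round sphere, and of its fractional version of order $2\gamma$. On the one hand, singular solutions are abundant. Bettiol, Gonz\'alez and Maalaoui \cite{BGM} construct many periodic ones on $S^n\setminus S^k$, and for $\gamma=1$ far more general singular sets occur \cite{MP,LZ}. On the other hand, three rigidity statements limit this multiplicity:
\begin{enumerate}
\item a solution with at most one singular point is a round metric;
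\item singular solutions obey a universal upper bound;
\item a solution singular along $S^k$ comes from a function on the hyperbolic factor of $S^n\setminus S^k\cong S^{n-k-1}\times H^{k+1}$.
\end{enumerate}
These go back to Caffarelli, Gidas and Spruck \cite{CGS}; see \cite{CLO,Li,CJSX,JQSX} for fractional versions. Their proofs rely on reflections in hyperspheres.

Round spheres form one of the four families of spheres that bound a symmetric space of negative curvature. The other three are the CR, quaternionic and octonionic spheres, and each carries a fractional Yamabe equation. The fractional CR equation is studied in \cite{BFM,FGMT,GMM1}, and singular solutions parallel to those of \cite{BGM} are constructed for $\gamma=1$ in \cite{Af,GMM2}. However, no nontrivial automorphism of these geometries fixes a hypersurface pointwise, so the reflections are missing.

\begin{problem}
Do statements {\rm(1)--(3)} hold on the CR, quaternionic and octonionic spheres?
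\end{problem}

We show that they do. Let $\K\in\{\R,\C,\mathbb H,\mathbb O\}$ and $d=\dim_\R\K$. Let $S$ be the unit sphere in $\K^{n+1}$, where $n\ge1$, and $n=1$ if $\K=\mathbb O$. Its homogeneous dimension is $Q=dn+2d-2$. Put $\Psi(z,w)=|1-z\cdot\bar w|^2$; for $\K=\mathbb O$ see \eqref{eq:Psi}. Up to a constant, the conformal fractional (sub-)Laplacian $P_\gamma$ is the inverse of
\begin{equation}\label{eq:G}
Gh(z)=c_0\int_S\Psi(z,\eta)^{-\frac{Q-2\gamma}4}\,h(\eta)\dd\sigma(\eta),
\end{equation}
where $\sigma$ is the uniform probability measure and $c_0$ is chosen so that $G1=1$ on $S$. We assume throughout that
\begin{equation}\label{eq:range}
0<\gamma<\min\big\{\tfrac Q2,\ \tfrac Q2-d+2\big\}.
\end{equation}
This is the whole interval $(0,\frac Q2)$ if $\K=\R$ or $\C$. In general it is the part of that interval on which $G$ is positive definite.

A \emph{solution} is a function $u\colon S\to(0,\infty]$ with $u^p\in L^1(S)$ and
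\begin{equation}\label{eq:main}
u=G(u^p)\ \text{ on }S,\qquad p=\tfrac{Q+2\gamma}{Q-2\gamma}.
\end{equation}
Its \emph{singular set} $\Lambda$ consists of the points near which $u$ is unbounded. Thus the equation holds across $\Lambda$ in the sense of distributions. The \emph{standard} solutions are
\[
u(\zeta)=\Big(\frac{1-|\xi|^2}{\Psi(\zeta,\xi)}\Big)^{\frac{Q-2\gamma}4},\qquad|\xi|<1 .
\]

\begin{mainthm}\label{thmA}
A solution with at most one singular point is standard.
\end{mainthm}

The Cayley transform identifies the complement of a point in $S$ with the Iwasawa group $N=\K^n\times\operatorname{Im}\K$, which is the Heisenberg group if $\K=\C$. Let $\varrho$ be its gauge distance. Theorem~\ref{thmA} says that every positive, locally bounded solution of
\begin{equation}\label{eq:group}
f(y)=\int_N\varrho(y,y')^{2\gamma-Q}f(y')^p\dd y'
\end{equation}
is a left translate of a rescaling of $c\big((1+\frac14|x|^2)^2+|t|^2\big)^{-\frac{Q-2\gamma}4}$. No decay, symmetry or finiteness of energy is assumed.

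For $\gamma=1$ and solutions of finite energy, this is the theorem of Jerison and Lee \cite{JL} if $\K=\C$, and of Ivanov, Minchev and Vassilev \cite{IMV} if $\K=\mathbb H$. Garofalo and Vassilev \cite{GV} conjectured it for all groups of Heisenberg type, and proved it on Iwasawa groups for partially symmetric solutions. On the Heisenberg group, the energy assumption was removed for $n=1$ in \cite{CLMR}, and weakened for $n\ge2$ in \cite{CLMR,FV}. These results rest on divergence identities. Even in the Riemannian setting, such identities reached orders four and six only recently \cite{Ve,LW}. For general $\gamma$, Frank and Lieb \cite{FL} and Christ, Liu and Zhang \cite{CLZ} identified the \emph{minimizers} of the Sobolev quotient, by an argument that does not apply to other solutions.

Prajapat and Varghese \cite{PV} state the classification for \eqref{eq:group} on the Heisenberg group, using moving planes with the reflections of \cite{BP}. These maps do not fix the moving plane pointwise, so the usual comparison of kernels is not available. We have not verified that argument, and we make no use of it. To our knowledge, Theorem~\ref{thmA} has not been claimed for $\K=\mathbb H$ or $\mathbb O$, and its octonionic case is new even for $\gamma=1$ and finite energy. We also believe the next two theorems to be new for every $\K\neq\R$ and every $\gamma$.

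\begin{mainthm}\label{thmB}
There is a constant $C=C(\K,n,\gamma)$ such that every solution with nonempty singular set $\Lambda$ satisfies
\[
u(\zeta)\le C\,d_S(\zeta,\Lambda)^{-\frac{Q-2\gamma}2},\qquad\text{where }d_S=\Psi^{1/4}.
\]
\end{mainthm}

\begin{mainthm}\label{thmC}
Let $0\le k<n$ and write $\zeta=(\zeta',\zeta'')\in\K^{k+1}\times\K^{n-k}$. A solution whose singular set is nonempty and contained in the subsphere $\{\zeta''=0\}$ depends only on $\zeta'$.
\end{mainthm}

Here $\zeta'$ ranges over the $\K$-hyperbolic space bounded by the subsphere. For $\K=\R$ and $k=1$, it is shown in \cite[Prop.~4.1]{BGM} that only modes constant on the spherical factor contribute to the Morse index. Theorem~\ref{thmC} is the nonlinear form of this phenomenon. For $\gamma=1$ we obtain the following version of both global theorems of \cite{CGS}.

\begin{corollary}\label{cor}
Let $\Delta_N$ be the sub-Laplacian of an Iwasawa group $N$ with $Q>2$. Every smooth positive solution of $-\Delta_Nf=f^{\frac{Q+2}{Q-2}}$ on $N$ has the form above. Every smooth positive solution on $N\setminus\{0\}$ that is unbounded near $0$ depends only on $|x|$ and $t$.
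\end{corollary}

The proofs treat the four geometries at once. We extend $u$ canonically to a function $U$ on the unit ball; for $\K=\C$, the function $\log U$ is plurisubharmonic. Certain second derivatives of $U$ are then subsolutions of a linear integral equation with positive kernel, and one of them is a supersolution. We maximize their quotient, and find that a positive maximum forces $u$ to be standard. The second-order operator involved is a form of the Hessian in the ambient space of \cite{GJMS,GG}. The positivity condition is akin to Alesker's plurisubharmonicity over $\mathbb H$ and $\mathbb O$ \cite{Al}. Since we use the full isometry group of the ball, groups of Heisenberg type that are not Iwasawa groups are not covered.

Section~\ref{sec:problem} collects background material. In Section~\ref{sec:standard} we study the standard solutions and use them to build two integral operators on the ball. The extension is constructed in Section~\ref{sec:ext}, and the main results are proved in Section~\ref{sec:rigid}.

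\section{The fractional Yamabe equation on rank one spheres}\label{sec:problem}

We use the parameters
\[
a=\tfrac{Q-2\gamma}4,\qquad s=\tfrac{Q+2\gamma}4,\qquad \beta=\tfrac d2-1,\qquad \nu=\tfrac{d(n+1)}2 .
\]
Thus $p=s/a$, $s-a=\gamma$ and $a+s=\nu+\beta=\frac Q2$. Condition \eqref{eq:range} reads $s>a>\max\{0,\beta\}$.

\subsection{The ball model}
The following facts are classical; see \cite[\S19]{Mo} and \cite{CDKR}. Regard $\K^{n+1}$ as the Euclidean space $\R^{2\nu}$. Each $v\ne0$ lies in a unique $\K$-line $L_v$, the $d$-plane spanned by a Hopf fiber. Let $\pi_v$ be the orthogonal projection onto $L_v$. Any two lines are isoclinic, that is,
\begin{equation}\label{eq:iso}
|v|^2|\pi_vw|^2=|w|^2|\pi_wv|^2=\tfrac1d|v|^2|w|^2\Tr(\pi_v\pi_w).
\end{equation}
The symmetric polynomial $\Psi$ is given in all four cases by
\begin{equation}\label{eq:Psi}
\Psi(z,\xi)=\Psi_\xi(z)=1-2\langle z,\xi\rangle+|\xi|^2|\pi_\xi z|^2=|\xi|^2\,\big|\pi_\xi z-\xi/|\xi|^2\big|^2,
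\end{equation}
with $\Psi_0=1$. Put $q(z)=1-|z|^2$. The unit ball $B$ is a model of $\K$-hyperbolic space, with curvature at most $-1$, volume element $\mathrm{vol}=q^{-a-s-1}\dd z$, and
\[
\chi(z,w):=\frac{q(z)q(w)}{\Psi(z,w)}=\cosh^{-2}\dist(z,w).
\]
Its radii are geodesics, and angles at the origin are Euclidean.

Write $b_\xi=q(\xi)/\Psi_\xi$, so that the standard solutions are $b_\xi^a$. An isometry $g$ with $g(\xi)=0$ extends smoothly to $\overline B$, satisfies $q\circ g=b_\xi\,q$, and has Jacobian $b_\xi^{a+s}$ on $S$. It acts on functions of weight $t$ by
\[
g_t^*U=b_\xi^t\,(U\circ g),\qquad\text{so that}\quad q^t\,g_t^*U=(q^tU)\circ g .
\]
We use \eqref{eq:G} for all $z\in\overline B$, and also for measures. Then $Gg_s^*=g_a^*G$. Hence $g_a^*$ permutes the solutions, and $Gb_\xi^s=b_\xi^a$ on $S$.

Given $e\in S$, the Cayley transform identifies $S\setminus\{e\}$ with $N$, and $-e$ with $0$. Up to constant factors,
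\begin{equation}\label{eq:cayley}
\Psi(\zeta,\eta)=\Psi_e(\zeta)\Psi_e(\eta)\varrho(\zeta,\eta)^4,\qquad \mathrm d\sigma=\Psi_e^{a+s}\dd y .
\end{equation}
So $f=\Psi_e^au$ transforms \eqref{eq:main} into \eqref{eq:group}, once Haar measure is suitably normalized. Left translations and dilations of $N$ are induced by isometries fixing $e$. The component $\pi_e\zeta$ is a function of $|x|$ and $t$.

\subsection{Spectrum and compactness}
The spherical harmonics of degree $l$ split into eigenspaces of $G$, with eigenvalues of the form
\begin{equation}\label{eq:spec}
\frac{(a)_i\,(a-\beta)_j}{(s)_i\,(s-\beta)_j},\qquad i\ge j\ge0,\quad i+j=l,
\end{equation}
where $(t)_i=\Gamma(t+i)/\Gamma(t)$; see \cite{JW,FL,CLZ}. In particular, $G$ is injective on measures, and the kernel of $1-pG$ consists of the linear functions. Integrating \eqref{eq:main} gives $\int u=\int u^p\ge(\int u)^p$, so every solution satisfies
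\begin{equation}\label{eq:mass}
\int_Su\dd\sigma=\int_Su^p\dd\sigma\le1 .
\end{equation}

The kernel of $G$ is the sum of a continuous kernel and a kernel, supported near the diagonal, whose integral in either variable is arbitrarily small. Therefore $G$ is compact on $L^1(S)$, and solutions are continuous off their singular sets. The same decomposition and \eqref{eq:mass} give the following.

\begin{lemma}\label{lem:cpt}
Let $\Omega\subset S$ be open, and let $u_j$ be solutions with $\limsup_j\sup_Zu_j<\infty$ for every compact $Z\subset\Omega$. Along a subsequence, $u_j^p\sigma$ converges weakly to a measure $\mu$, and $u_j\to G\mu$ locally uniformly in $\Omega$. In particular, $\mu=(G\mu)^p\sigma$ on $\Omega$.
\end{lemma}

\section{On the standard solutions}\label{sec:standard}

\subsection{A gap phenomenon}
We first show that a standard solution cannot be perturbed by singularities confined to a hemisphere.

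\begin{proposition}\label{prop:gap}
Let $Z$ be a compact null set contained in an open hemisphere. If solutions $u_j$ converge to $1$ locally uniformly on $S\setminus Z$, then $u_j$ is standard for large $j$.
\end{proposition}

\begin{proof}
By \eqref{eq:mass}, $u_j\to1$ in $L^1$. So $I_j(\xi)=\int b_\xi^su_j\dd\sigma$ converges locally uniformly to $\int b_\xi^s\dd\sigma$. The limit has a strict maximum at $\xi=0$, by H\"older's inequality and $\int b_\xi^{a+s}\dd\sigma=1$. Hence $I_j$ has local maxima $\xi_j\to0$. Applying isometries that tend to the identity, we may assume $\xi_j=0$. Then $\int\zeta\,u_j\dd\sigma=0$.

Write $u_j=1+\varphi$ and $h=u_j^p-1-p\varphi$. By convexity $h\ge0$, and $(1-pG)\varphi=Gh$. The Fredholm alternative in $L^1$ yields
\[
\|\varphi\|_{L^1}\le C\|h\|_{L^1},\qquad\int_S\zeta\,h\dd\sigma=0 .
\]
Choose $e\in S$ and $c>0$ such that $Z$ lies in the cap $Y=\{\langle\zeta,e\rangle>c\}$. The second relation gives $c\int_Yh\le\int_{S\setminus Y}h$. On $S\setminus Y$ we have $\varphi\to0$ uniformly, so $h\le C\varphi^2$ there. Thus $\|\varphi\|_{L^1}\le o(1)\|\varphi\|_{L^1}$, and $\varphi=0$ for large $j$.
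\end{proof}

\subsection{Two operators on the ball}
Linear identities on $\overline B$ can be checked on the functions $\Psi_\xi^{-t}$, by part (ii) of the next lemma.

\begin{lemma}\label{lem:dense}
Let $t>\max\{0,\beta\}$.
\begin{enumerate}
\item[(i)] If $r|\xi|<1$, the mean of $\Psi_\xi^{-t}$ over $\{|z|=r\}$ is
\begin{equation}\label{eq:mean}
\sum_{j\ge0}\frac{(t)_j(t-\beta)_j}{(\nu)_j\,j!}\,(r|\xi|)^{2j}.
\end{equation}
The coefficients are comparable to $(j+1)^{2t-a-s-1}$.
\item[(ii)] The functions $\Psi_\xi^{-t}$, $\xi\in B$, span a dense subspace of $C^2(\overline B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\R^d$ we have $\Delta|w|^{-2t}=4t(t-\beta)|w|^{-2t-2}$. By \eqref{eq:Psi}, it follows that $\Delta^j\Psi_\xi^{-t}(0)=4^j(t)_j(t-\beta)_j|\xi|^{2j}$. Pizzetti's formula for spherical means and Stirling's formula give (i).

For each line $L$, the closed span in (ii) contains $|\pi_Lz-\eta|^{-2t}$ for $\eta\in L$, $|\eta|>1$. It also contains the iterated Laplacians of this function in $\eta$, and hence every $\Psi_\xi^{-t-j}$. As $j\to\infty$, we have $\Psi_{v/j}^{-t-j}\to e^{2\langle z,v\rangle}$ in $C^2(\overline B)$. Differentiating in $v$ produces all polynomials.
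\end{proof}

Let $F={}_2F_1(a+1,a+1-\beta;2;\cdot)$, so that $F\ge1$ on $[0,1)$. For constants $c_1,c_2>0$, define
\begin{gather*}
Kf(z)=c_1\int_B\chi(z,w)^{a+1}F(\chi(z,w))\,f(w)\,\mathrm{vol}(w),\\
Tf=q^{-a-1}K(q^{s+1}f),\qquad G^+H=G(H|_S)+c_2\,q^{-a}K(q^sH).
\end{gather*}
Since $K$ commutes with isometries, $Tg_{s+1}^*=g_{a+1}^*T$ and $G^+g_s^*=g_a^*G^+$.

\begin{proposition}\label{prop:ops}
The constants $c_1,c_2>0$ can be chosen so that, for all $\xi\in B$,
\begin{equation}\label{eq:ops}
Tb_\xi^{s+1}=b_\xi^{a+1}\quad\text{and}\quad G^+b_\xi^s=b_\xi^a\quad\text{in }B.
\end{equation}
\end{proposition}

\begin{proof}
By equivariance, it suffices to show that $T\Psi_\xi^{-s-1}(0)$ and $G^+\Psi_\xi^{-s}(0)$ both equal $q(\xi)^{-\gamma}=\sum_j\frac{(\gamma)_j}{j!}|\xi|^{2j}$. Suppose that $f$ has spherical means $\sum f_jr^{2j}$, and substitute $x=1-r^2$. Then $Tf(0)$ is a constant multiple of $\sum f_jA_j$. For a suitable value of $c_1c_2$, we also have $G^+f(0)=c_0\sum f_jB_j$. Here
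\begin{align*}
A_j&=\int_0^1xF(x)(1-x)^{\nu+j-1}\dd x=\frac{\Gamma(\nu+j)\Gamma(\gamma+j)}{\Gamma(s+1+j)\Gamma(s+1-\beta+j)},\\
B_j&=1+a(a-\beta)\int_0^1F(x)(1-x)^{\nu+j-1}\dd x=\frac{\Gamma(\nu+j)\Gamma(\gamma+j)}{\Gamma(s+j)\Gamma(s-\beta+j)} .
\end{align*}
Indeed, termwise integration gives
\[
A_j=\frac{{}_2F_1(a+1,a+1-\beta;\nu+j+2;1)}{(\nu+j)(\nu+j+1)},\qquad B_j={}_2F_1(a,a-\beta;\nu+j;1),
\]
and Gauss's summation formula applies. Letting $r|\xi|\to1$ in \eqref{eq:mean} with $t=a$ shows that $c_0B_0=1$. Choose $c_1$ so that $T1(0)=1$. Inserting the coefficients \eqref{eq:mean} for $t=s+1$ and $t=s$ now proves both claims.
\end{proof}

We record some consequences. With respect to the measure $q\dd z$, the operator $T$ has the symmetric kernel $c_1\Psi^{-a-1}F(\chi)$, and $T1=1$. So $T$ is a contraction on each $L^\ell(q\dd z)$, $1\le\ell\le\infty$, and the kernel of $K$ is locally integrable. Since $\Psi\le4$,
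\begin{equation}\label{eq:lower}
Tf\ge c\int_Bf\,q\dd z\qquad\text{for }f\ge0 .
\end{equation}
Likewise $G^+$ is positive and $G^+1=1$, so it contracts the supremum norm. By Lemma~\ref{lem:dense}(ii), if $H\in C(\overline B)$, then $G^+H$ extends continuously to $\overline B$, with boundary values $G(H|_S)$.

\section{The plurisubharmonic extension}\label{sec:ext}

\subsection{A cone of quadratic polynomials}
Call a quadratic form \emph{Hermitian} if it is constant on the unit sphere of each line. Let $\mathcal P$ be the space of polynomials $y\mapsto A[y]$ of degree at most two whose quadratic part $A_2$ is Hermitian. It contains every $\Psi_\xi$, by \eqref{eq:iso}. Set
\[
\tr A=\tfrac1{2d}\Delta A,\qquad E(A)=A[0]-\tr A,\qquad \mathcal C=\{A\in\mathcal P: A\ge0,\ E(A)\ge0\},
\]
where $A\ge0$ means that $A[y]\ge0$ for all $y\in\R^{2\nu}$. Then $\mathcal C$ is a closed convex cone, and $E(\Psi_\xi)=q(\xi)$. A nonnegative $A\in\mathcal P$ is a sum of squares of affine functions, so
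\begin{equation}\label{eq:lip}
\big(\sqrt{A[y]}-\sqrt{A[y']}\,\big)^2\le A_2(y-y')\le|y-y'|^2\tr A .
\end{equation}
In particular, $\|A\|\le CA[0]$ on $\mathcal C$.

For $t\in\{a,s\}$, define a linear differential operator $D_t$ with values in $\mathcal P$ by
\[
D_tU(z)[y]=U(z)-\frac{\langle\nabla U(z),v\rangle}t+\frac{|v|^2\Tr(\pi_v\nabla^2U(z))}{4t(t-\beta)},\qquad v=y-z .
\]
All derivatives are Euclidean. The last term is a Hermitian form in $v$, as one sees by diagonalizing $\nabla^2U$ and using \eqref{eq:iso}. The same computation gives $\tr D_tU=\Delta U/(4t(t-\beta))$. The next identity takes the place of reflections.

\begin{proposition}\label{prop:comm}
If $H\in W^{2,\ell}(B)$ with $2\nu<\ell<\infty$, then $G^+H\in W^{2,\ell}_{\rm loc}(B)$ and
\begin{equation}\label{eq:comm}
D_aG^+H=TD_sH .
\end{equation}
\end{proposition}

\begin{proof}
We have $\nabla\Psi_\xi\in L_\xi$, $|\nabla\Psi_\xi|^2=4|\xi|^2\Psi_\xi$ and $\nabla^2\Psi_\xi=2|\xi|^2\pi_\xi$. By \eqref{eq:iso},
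\[
|v|^2\Tr(\pi_v\nabla^2\Psi_\xi^{-t})=\big(4t(t+1)-2td\big)\,\Psi_\xi^{-t-1}|\xi|^2|\pi_\xi v|^2 ,
\]
and the constant equals $4t(t-\beta)$. Taylor's formula for $\Psi_\xi$ at $z$ therefore gives
\begin{equation}\label{eq:Db}
D_tb_\xi^t(z)=b_\xi^{t+1}(z)\,\frac{\Psi_\xi}{q(\xi)} .
\end{equation}
By \eqref{eq:ops}, the identity \eqref{eq:comm} holds for $H=b_\xi^s$. By Lemma~\ref{lem:dense}(ii), it holds in the sense of distributions for all $H\in W^{2,\ell}(B)$. Taking the trace shows that $\Delta G^+H\in L^\ell_{\rm loc}$, which gives the regularity.
\end{proof}

We turn to the nonlinearity. For $U=e^{t\phi}$ and $\alpha=\frac12\nabla\phi$, direct substitution gives
\begin{equation}\label{eq:split}
D_tU=U\Big(R+\frac{\Phi}{t-\beta}\Big),
\end{equation}
where the polynomials
\[
R[y]=\Psi(v,\alpha)\ge0,\qquad\Phi[y]=\tfrac14|v|^2\big(\Tr(\pi_v\nabla^2\phi)+\beta|\pi_v\nabla\phi|^2\big)
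\]
do not depend on $t$. If $\K=\C$, then $\Phi$ is the Levi form of $\phi$.

\begin{definition}
A positive function $U\in\bigcap_{\ell<\infty}W^{2,\ell}_{\rm loc}(B)$ is \emph{$t$-admissible} if $D_tU\in\mathcal C$ almost everywhere.
\end{definition}

\begin{lemma}\label{lem:adm}
Let $U$ be $t$-admissible.
\begin{enumerate}
\item[(i)] We have $\Phi\ge0$ and $E(\Phi)\le-q\tr\Phi$.
\item[(ii)] For $\zeta\in S$, the function $(1+r)^{2t}U(r\zeta)$ is nondecreasing in $r\in[0,1)$.
\item[(iii)] On each compact subset of $B$ we have $|\nabla U|+\|D_tU\|\le CU$, with $C$ independent of $U$. A sequence of $t$-admissible functions with $c\le U_j(0)\le C$ subconverges to a $t$-admissible function, in $C^1_{\rm loc}$ and weakly in $W^{2,\ell}_{\rm loc}$.
\item[(iv)] If $t=a$, then $U^p$ is $s$-admissible, and
\begin{equation}\label{eq:power}
D_sU^p=U^{p-1}D_aU-\theta\,U^p\Phi,\qquad\theta=\tfrac1{a-\beta}-\tfrac1{s-\beta}>0 .
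\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be a line. If $\pi_L\alpha\ne0$, then $R$ vanishes at $v=\pi_L\alpha/|\pi_L\alpha|^2\in L$. Otherwise $R=1$ for all $v\in L$. In either case, \eqref{eq:split} forces the Hermitian form $\Phi$ to be nonnegative for $v\in L$. By \eqref{eq:lip}, $\Phi[0]\le|z|^2\tr\Phi$. This proves (i).

From (i) and $E(D_tU)\ge0$ we get
\[
0\le\frac{q\tr\Phi}{t-\beta}\le E(R)=\Psi(-z,\alpha)-|\alpha|^2\le1+2\langle z,\alpha\rangle-q|\alpha|^2 .
\]
At $z=r\zeta$ this implies $\langle\alpha,\zeta\rangle\ge-1/(1+r)$, which is (ii). It also bounds $\alpha$ and $\Phi$ locally, and hence $D_tU/U$ and $\Delta U/U$. Elliptic estimates and the convexity of $\mathcal C$ give (iii). Finally, $U^p=e^{s\phi}$ if $U=e^{a\phi}$, so (iv) follows from \eqref{eq:split} and (i).
\end{proof}

\subsection{Existence of the extension}
The construction applies to every solution, whatever its singular set.

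\begin{proposition}\label{prop:ext}
To each solution $u$ one can assign an $a$-admissible function $U$, in such a way that $g_a^*U$ is assigned to $g_a^*u$, and
\begin{gather}
G(u^p)(r\zeta)\le U(r\zeta)\le\big(\tfrac2{1+r}\big)^{2a}u(\zeta),\qquad\lim_{r\to1}U(r\zeta)=u(\zeta),\label{eq:sandwich}\\
D_sU^p\in L^1(q\dd z),\qquad D_aU=TD_sU^p .\label{eq:fixed}
\end{gather}
\end{proposition}

\begin{proof}
For $\eta\in S$ we have $D_a\Psi_\eta^{-a}(z)=\Psi_\eta(z)^{-a-1}\Psi_\eta\in\mathcal C$, by the computation leading to \eqref{eq:Db}. So $U_0=G(u^p)$ is $a$-admissible. Lemma~\ref{lem:adm}(ii) for $\Psi_\eta^{-a}$ and monotone convergence show that $U_0$ satisfies \eqref{eq:sandwich}. Let $\mathcal E$ be the set of $a$-admissible functions satisfying \eqref{eq:sandwich}. We claim that, for $U\in\mathcal E$,
\[
U':=U_0+c_2\,q^{-a}K(q^sU^p)\in\mathcal E,\qquad D_sU^p\in L^1(q\dd z),\qquad D_aU'=TD_sU^p .
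\]

Put $H=U^p$ and $H_\rho(z)=H(\rho z)$ for $\frac12\le\rho<1$. Since $D_sH_\rho(z)[y]=D_sH(\rho z)[\rho y]$, the function $H_\rho$ is $s$-admissible. By Proposition~\ref{prop:comm} and positivity of $T$, the function $G^+H_\rho$ is $a$-admissible. Its boundary values are $G(H_\rho|_S)\le(\frac2{1+\rho})^{2s}u$, so Lemma~\ref{lem:adm}(ii) gives
\[
G^+H_\rho(r\zeta)\le\big(\tfrac2{1+r}\big)^{2a}\big(\tfrac2{1+\rho}\big)^{2s}u(\zeta).
\]
As $(1+\rho|z|)^{2s}H_\rho(z)$ increases with $\rho$, monotone convergence shows that $G^+H_\rho\to U'$ pointwise when $\rho\to1$. By Lemma~\ref{lem:adm}(iii), $U'\in\mathcal E$.

By \eqref{eq:lower}, \eqref{eq:comm} and Lemma~\ref{lem:adm}(iii), the integrals $\int_BD_sH(\rho z)[0]\,q\dd z$ are bounded as $\rho\to1$. Changing variables and applying Fatou's lemma, we get $D_sH\in L^1(q\dd z)$. Since $q(z)\le q(\rho z)$, dilations are uniformly bounded on this space, and so $D_sH_\rho\to D_sH$ in it. Passing to the limit in \eqref{eq:comm} proves the claim.

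The sequence defined by $U_{j+1}=U_j'$ is increasing and lies in $\mathcal E$. Its limit $U$ belongs to $\mathcal E$ and satisfies $U'=U$, which gives \eqref{eq:fixed}. Each step of the iteration commutes with isometries.
\end{proof}

Put $V=q^aU$. When $u$ is replaced by $g_a^*u$, this function is replaced by $V\circ g$. Hence \eqref{eq:mass} and \eqref{eq:sandwich} give the universal bounds
\begin{equation}\label{eq:univ}
V\le4^a,\qquad\int_SU(r\zeta)^p\dd\sigma\le4^s .
\end{equation}
For a linear functional $J$ on $\mathcal P$, define
\[
J_a=q^{a+1}J(D_aU),\qquad J_s=q^{s+1}J(D_sU^p),\qquad\widehat J(\xi)=J(\Psi_\xi)/q(\xi).
\]
By \eqref{eq:fixed}, $J_a=KJ_s$. Since $J_s$ is locally bounded, $J_a$ is continuous. By Lemma~\ref{lem:adm}(iii), it is bounded on compact sets independently of $u$.

If $\widehat J\circ g=\tau\widehat J$ for a constant $\tau>0$, then replacing $u$ by $g_a^*u$ replaces $J_t$ by $\tau^{-1}J_t\circ g$. Indeed, this is an identity between differential operators, which holds on the functions $b_\xi^t$ by \eqref{eq:Db}, and so in general by Lemma~\ref{lem:dense}(ii). As $\widehat E=1$, it applies to $E$ with every isometry.

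Let $M$ be a linear functional that is nonnegative on nonnegative polynomials. Then Lemma~\ref{lem:adm}(i),(iv) give the basic inequalities
\begin{equation}\label{eq:subsuper}
E_s\ge V^{p-1}E_a+\theta q^2V^p\tr\Phi,\qquad 0\le M_s\le V^{p-1}M_a .
\end{equation}

\subsection{The case of equality}
The last term in the first inequality of \eqref{eq:subsuper} measures the distance from the standard solutions.

\begin{lemma}\label{lem:equality}
Let $U_j$ be the extensions of solutions $u_j$. Suppose that $U_j(0)\ge c>0$ and $\tr\Phi_j\to0$ in $L^1_{\rm loc}(B)$. Then $U_j$ subconverges to a positive multiple of $b_\xi^a$ for some $\xi\in B$.
\end{lemma}

\begin{proof}
Let $U$ be a limit given by Lemma~\ref{lem:adm}(iii). Its form $\Phi$ vanishes. By \eqref{eq:lower} and \eqref{eq:fixed}, after passing to the limit, almost every $z_0$ satisfies
\[
A_0:=U(z_0)R(z_0)=D_aU(z_0)\ \ge\ c\int_{B'}D_sU^p\,q\dd z\ \ge\ 0
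\]
for all balls $B'\Subset B$. Fix such a point. Either $A_0$ is constant, or it is a multiple of $|\pi_L(y-y_0)|^2$ for some line $L$ and some $y_0\in L$.

Every $A\in\mathcal P$ with $0\le A\le A_0$ is a multiple of $A_0$. This is clear in the first case. In the second, $A[y]=A_2(\pi_L(y-y_0))$, and $A_2$ is Hermitian. It follows that $D_sU^p(z)$ is a multiple of $A_0$ for almost every $z$. Comparing values and gradients at $y=z$ gives $\nabla\log U=-a\nabla\log A_0$.

Since $\nabla\log U$ is locally bounded, $A_0$ has no zero in $B$. So $U$ is a multiple of $\Psi_\xi^{-a}$ with $|\xi|\le1$. If $|\xi|=1$, then \eqref{eq:mean} with $t=s$ contradicts \eqref{eq:univ}.
\end{proof}

\begin{corollary}\label{cor:E}
For each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that every solution satisfies $E_a\ge c(\varepsilon)$ on $\{V\ge\varepsilon\}$.
\end{corollary}

\begin{proof}
Otherwise, after applying isometries, there are solutions with $U_j(0)\ge\varepsilon$ and $E_{a,j}(0)\to0$. By \eqref{eq:lower}, $E_{s,j}\to0$ in $L^1_{\rm loc}$. By \eqref{eq:subsuper}, Lemma~\ref{lem:equality} applies. Its limit has $E_s>0$ by \eqref{eq:Db}, a contradiction.
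\end{proof}

\section{Rigidity of singular solutions}\label{sec:rigid}

We treat a point and a subsphere together, using the following data:
\[
\begin{array}{llll}
\text{(a)}&\Lambda_0=\{e\},&m=\Psi_e,&M(A)=A[e];\\[3pt]
\text{(b)}&\Lambda_0=S\cap\{z''=0\},\quad&m=|z''|^2,\quad&M(A)=\frac1{2d}\Delta_{y''}A .
\end{array}
\]
In both cases $\sqrt m$ is the Euclidean distance to an affine subspace, $M$ is nonnegative on nonnegative polynomials, and $\widehat M=m/q$.

In case (a), the level sets of $\widehat M$ are the horospheres at $e$. The group $N$ acts transitively on each of them, and dilations multiply $\widehat M$ by constants. In case (b), $\widehat M=\sinh^2\dist(\cdot,B_0)$, where $B_0=B\cap\{z''=0\}$. This subspace is totally geodesic, and its stabilizer acts transitively on it.

\subsection{A maximum principle}
We show that the quotient $M_a/E_a$ is controlled by its values where $V$ is not small.

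\begin{proposition}\label{prop:max}
Let $u$ be a solution with $u\le Cm^{-a}$. There is $\varepsilon>0$ with the following property: if $\lambda\ge0$ and $M_a\le\lambda E_a$ on $\{V\ge\varepsilon\}$, then $M_a\le\lambda E_a$ on $B$.
\end{proposition}

\begin{proof}
We find $\delta\in(0,1)$ and $\varepsilon>0$ such that $\omega=q^{a+1-\delta}$ satisfies
\begin{equation}\label{eq:schur}
\int_B\omega M_s\,\mathrm{vol}<\infty,\qquad K\big(V^{p-1}\one_{\{V<\varepsilon\}}\,\omega\big)\le\tfrac12\omega .
\end{equation}
This suffices. Indeed, by \eqref{eq:subsuper} and the hypothesis, $f=(M_s-\lambda E_s)_+\le M_s$ obeys
\[
f\le V^{p-1}(M_a-\lambda E_a)_+\le V^{p-1}\one_{\{V<\varepsilon\}}Kf .
\]
Integrating against $\omega$ and using the symmetry of $K$ gives $f=0$. Hence $M_a-\lambda E_a\le Kf=0$.

\smallskip
\emph{Step 1: the first part of \eqref{eq:schur}.} Let $h=M(D_sU^p)$. Then $h\in L^1(q\dd z)$ and $h\le U^{p-1}Th$, and we must show that $\int hq^{1-\delta}\dd z<\infty$. Let $0<2\tau<\eta<1$.

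Suppose that $|z-e|\le\eta$ for some $e\in\Lambda_0$, and let $A=D_sU^p(z)\in\mathcal C$. By \eqref{eq:lip}, $A[e]\le2A[z]+2\eta^2A[0]$. In case (b), \eqref{eq:lip} also gives
\[
M(A)\le\tr A-A_2(e)\le A[0]-\big(\sqrt{A[0]}-\sqrt{A[e]}\,\big)^2\le\eta A[0]+A[e]/\eta .
\]
As $A[z]=U^p(z)$, in both cases $h\le3\eta\,D_sU^p[0]+2U^p/\eta$. Since $q\le2\eta$ at such points, \eqref{eq:fixed} and \eqref{eq:univ} show that they contribute at most $C\eta$ to $\int hq\dd z$.

At the remaining points $z=r\zeta$ of $\{q<\tau\}$ we have $m(\zeta)\ge c\eta^4$. So $h\le C\eta^{-4\gamma}Th$ there, by \eqref{eq:sandwich}. Now average the identity $T\Psi_\xi^{-s-1}=q(\xi)^{-\gamma}\Psi_\xi^{-a-1}$ over $\{q(\xi)=\tau\}$, and put $\gamma'=\min\{\gamma,1\}$. By \eqref{eq:mean}, the average of $\Psi_\xi^{-s-1}$ is at least $c\tau^{-\gamma-2}$ on $\{q<\tau\}$, and the average of $\Psi_\xi^{-a-1}$ is at most $C\tau^{\gamma'-2}$ on $B$. Hence $T\one_{\{q<\tau\}}\le C\tau^{\gamma'}$. By the symmetry of $T$,
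\[
\int_{\{q<\tau\}}hq\dd z\le C\eta+C\eta^{-4\gamma}\tau^{\gamma'} .
\]
Take $2\delta=\gamma'/(1+4\gamma)$ and $\eta=\tau^{2\delta}$. For small $\tau$ the right side is at most $C\tau^{2\delta}$, and summing over dyadic $\tau$ completes this step.

\smallskip
\emph{Step 2: the second part of \eqref{eq:schur}.} Fix $z\in B$. The ball of hyperbolic radius one about $z$ contributes at most $C\varepsilon^{p-1}\omega(z)$. Outside it, the kernel of $K$ is at most $C\chi^{a+1}$.

Let $z_i$ be the point at distance $i=0,1,\dots$ from $z$ on the geodesic segment from $z$ to $0$. Since triangles are thin, for each $w$ there is $i$ with
\[
\dist(0,w)+\dist(w,z)\ge\dist(0,z)+2\dist(w,z_i)-C .
\]
Recall that $q=\chi(0,\cdot)$ and that $\chi$ is comparable to $e^{-2\dist}$. So $\chi(z,w)q(w)\le Cq(z)\chi(z_i,w)^2$. The triangle inequality gives $q(w)\ge ce^{2i}q(z)\chi(z_i,w)$. Consequently,
\[
\chi(z,w)^{a+1}\omega(w)\le C\omega(z)\sum_ie^{-2\delta i}\chi(z_i,w)^{2a+1}.
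\]
After an isometry that moves $z_i$ to the origin,
\[
\int_B\chi(z_i,\cdot)^{2a+1}V^{p-1}\one_{\{V<\varepsilon\}}\,\mathrm{vol}=\int_B\widetilde U^{p-1}\one_{\{q^a\widetilde U<\varepsilon\}}\dd z,
\]
where $\widetilde U$ is the extension of another solution. On $\{q^a\ge\sqrt\varepsilon\}$ the last integrand is at most $\varepsilon^{(p-1)/2}$. The complement has small measure, and $\int\widetilde U^p\dd z\le C$ by \eqref{eq:univ}. So the integral tends to zero with $\varepsilon$, uniformly in $z_i$. This proves \eqref{eq:schur} for small $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $u$ be a solution with $u\le Cm^{-a}$. In case {\rm(a)}, $u$ is standard. In case {\rm(b)}, $u$ is standard or depends only on $\zeta'$.
\end{proposition}

\begin{proof}
Assume that $u$ is not standard. We have $m(r\zeta)\le2m(\zeta)+2q(r\zeta)$. So \eqref{eq:sandwich} and \eqref{eq:univ} give $U\le Cm^{-a}$ on $B$, that is, $V\le C\widehat M^{-a}$. Take $\varepsilon$ from Proposition~\ref{prop:max}, and set
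\[
\lambda=\sup_{\{V\ge\varepsilon\}}M_a/E_a ,
\]
with $\lambda=0$ if this set is empty. On $\{V\ge\varepsilon\}$ we have $\widehat M\le C$, and $c\le E_a\le C$ by Corollary~\ref{cor:E}. In case (a), equivariance under the isometries fixing $e$ gives $M_a\le C\widehat M$. In case (b), the stabilizer of $B_0$ moves each point of $\{\widehat M\le C\}$ into a fixed compact set, so $M_a\le C$ there. Thus $\lambda<\infty$, and $M_a\le\lambda E_a$ on all of $B$.

Suppose that $\lambda>0$, and take a maximizing sequence $z_j$. In case (a), $\widehat M(z_j)$ is also bounded away from zero. So, in both cases, isometries preserving $\widehat M$ move the $z_j$ into a compact set. We obtain nonstandard solutions $u_j\le Cm^{-a}$, with the same constant $C$ and with $U_j(0)\ge c$. By \eqref{eq:subsuper},
\[
\lambda E_{s,j}-M_{s,j}\ge\lambda\theta q^2V_j^p\tr\Phi_j\ge0 .
\]
The image of the left side under $K$ is $\lambda E_{a,j}-M_{a,j}$, which tends to zero at the moved points. By \eqref{eq:lower}, the left side tends to zero in $L^1_{\rm loc}$. Lemma~\ref{lem:equality} now gives $U_j\to\kappa b_\xi^a$ along a subsequence, with $\kappa>0$. By \eqref{eq:Db}, $\widehat M(\xi)=\lambda$.

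Apply Lemma~\ref{lem:cpt} on $S\setminus\Lambda_0$. Letting $j\to\infty$ and then $r\to1$ in \eqref{eq:sandwich} shows that $G\mu=\kappa b_\xi^a$ off the null set $\Lambda_0$. Since $G$ is injective, $\mu=\kappa b_\xi^s\sigma$. But $\mu=(G\mu)^p\sigma$ off $\Lambda_0$, so $\kappa=1$.

Move $\xi$ to the origin. Then the solutions $u_j$ converge to $1$ locally uniformly off the image of $\Lambda_0$. This image lies in an open hemisphere. In case (a) it is a point. In case (b) we have $\xi\notin B_0$, because $\widehat M(\xi)>0$. By triangle comparison, the directions from $\xi$ to $\Lambda_0$ then make an acute angle with the direction to the nearest point of $B_0$. Proposition~\ref{prop:gap} says that $u_j$ is standard for large $j$, a contradiction.

Therefore $\lambda=0$ and $M_a\equiv0$. In case (a), the polynomial $A=D_aU(0)$ vanishes at $e$. Then \eqref{eq:lip} gives $E(A)\le0$, contradicting Corollary~\ref{cor:E}. In case (b), \eqref{eq:split} gives $0=M(R)=|\alpha''|^2$. So $U$ depends only on $z'$, and by \eqref{eq:sandwich} $u$ depends only on $\zeta'$.
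\end{proof}

\subsection{Removing the growth assumption}
We finish with Schoen's point selection argument, in which Proposition~\ref{prop:gap} supplies the contradiction.

\begin{lemma}\label{lem:blowup}
Let $u$ be a nonstandard solution, let $e\in S$, and regard $f=\Psi_e^au$ as a function on $N$. If $f$ is locally bounded on the gauge ball of radius $\rho$ about $y$, then $f(y)\le C\rho^{-2a}$, where $C=C(\K,n,\gamma)$.
\end{lemma}

\begin{proof}
By invariance we may fix $e$, $y=0$ and $\rho=2$. Suppose that there are such functions with $f_j(0)\to\infty$. Let $y_j$ maximize $(1-\varrho(0,\cdot))^{2a}f_j$ on the closed unit ball. Translate $y_j$ to $0$, and dilate so that the value there is one. The new functions are at most $4^a$ on balls about $0$ of radius $\frac12f_j(0)^{1/(2a)}\to\infty$.

Apply Lemma~\ref{lem:cpt} on $S\setminus\{e\}$ to the corresponding nonstandard solutions $u_j$. The limit $u_\infty$ is nonzero, and for some $c\ge0$ it satisfies
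\[
u_\infty\le4^a\Psi_e^{-a},\qquad u_\infty=G(u_\infty^p)+c\,\Psi_e^{-a}.
\]
Since $u_\infty^p\in L^1(S)$ and $\Psi_e^{-s}\notin L^1(S)$, we have $c=0$. By Proposition~\ref{prop:main}, $u_\infty$ is standard. After a fixed isometry, Proposition~\ref{prop:gap} shows that $u_j$ is standard for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $e$ with $\Lambda\subset\{e\}$. If $u$ were not standard, letting $\rho\to\infty$ in Lemma~\ref{lem:blowup} would give $f\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Given $\zeta\notin\Lambda$, take $e=-\zeta$. By \eqref{eq:cayley} and $\Psi\le4$, the gauge ball of radius $c\,d_S(\zeta,\Lambda)$ about $\zeta$ misses $\Lambda$. Since $\Psi_e(\zeta)=4$, Lemma~\ref{lem:blowup} gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
For $\eta\in\Lambda$ we have $\Psi(\zeta,\eta)^{1/2}\ge1-|\zeta'|\ge\frac12|\zeta''|^2$. Theorem~\ref{thmB} thus gives $u\le C|\zeta''|^{-2a}$, and case (b) of Proposition~\ref{prop:main} applies.
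\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The value $\gamma=1$ satisfies \eqref{eq:range}, and the fundamental solution of $\Delta_N$ is a multiple of $\varrho^{2-Q}$ \cite{Ka}. Points are polar, so in both cases $f$ is a positive superharmonic function on $N$. By the Riesz representation and Liouville theorems \cite{BLU},
\[
f(y)=c\int_N\varrho(y,y')^{2-Q}f(y')^p\dd y'+c'\varrho(y,0)^{2-Q}+c''
\]
with $c',c''\ge0$. The integral would diverge if $c'$ or $c''$ were positive. Hence a multiple of $f$ solves \eqref{eq:group}. The first statement is now Theorem~\ref{thmA}. The second is Theorem~\ref{thmC} with $k=0$, applied to the line through $\pm e$.
\end{proof}

\end{document}
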